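\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\i{^{-1}}\def\<{\langle}\def\>{\rangle}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\G{\Gamma}\def\d{\delta}
\def\s{\sigma}\def\l{\lambda}\def\k{\kappa}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\FF{\mathbb F}\def\JJ{\mathbb J}\def\DD{\mathbb D}
\def\kk{\mathbf k}\def\bH{\mathbf H}
\def\co{\mathcal O}\def\ca{\mathcal A}\def\cb{\mathcal B}\def\cc{\mathcal C}
\def\ce{\mathcal E}\def\cf{\mathcal F}\def\cg{\mathcal G}\def\cl{\mathcal L}
\def\cm{\mathcal M}\def\cn{\mathcal N}\def\cs{\mathcal S}\def\ct{\mathcal T}
\def\cw{\mathcal W}\def\cx{\mathcal X}
\def\Sht{\mathrm{Sht}}\def\Bun{\mathrm{Bun}}\def\Gr{\mathrm{Gr}}\def\Mon{\mathrm{Mon}}
\def\Aut{\mathrm{Aut}}\def\pr{\mathrm{pr}}\def\ad{\mathrm{ad}}\def\der{\mathrm{der}}
\def\scn{\mathrm{sc}}\def\sst{\mathrm{ss}}\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}

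\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Connected components beyond parahoric level]{Connected components of closed affine Deligne-Lusztig varieties beyond parahoric level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Affine Deligne-Lusztig varieties; local shtukas; connected components.}

\begin{abstract}
For any reductive group over a local field of either characteristic, we compute the connected components, at every level, of the tower lying over a closed affine Deligne-Lusztig variety. In the hyperspecial Hodge-Newton irreducible case, we show that each component stays connected over every single point of the variety.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{} Closed affine Deligne-Lusztig varieties describe the special fibers of Rapoport-Zink spaces of parahoric level. The generic fibers form a tower in which any compact open subgroup is allowed as a level, and the components of the tower map onto those of the special fiber. This paper computes the components at all levels.

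Let $F$ be a non-archimedean local field of either characteristic, with uniformizer $t$ and residue field $\FF_q$ of characteristic $p$. Write $L$ for its completed maximal unramified extension, $\kk$ for the residue field of $L$, and $\s$ for the Frobenius. Let $G$ be a connected reductive group over $F$. A geometric conjugacy class of cocharacters $\l$, an element $b\in G(L)$ and a $\s$-stable parahoric subgroup $P\subseteq G(L)$ give
$$X(\l,b)_P=\{gP\in G(L)/P;\ g\i b\s(g)\in P\,\mathrm{Adm}(\l)P\}.$$

Let $\Delta$ be the set of Galois orbits of simple roots in the based root datum of $G$. For $\a\in\Delta$ let $\a^\vee$ be the sum of the corresponding coroots. Let $\nu_b$ and $\k(b)$ be the dominant Newton point and the Kottwitz invariant of $b$. Let $\l^\diamond$ be the Galois average of the dominant representative of $\l$, and $\l^\natural$ its class in the Galois coinvariants of $\pi_1(G)$. The pair $(\l,b)$ is \emph{acceptable} if $\k(b)=\l^\natural$ and
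$$\l^\diamond-\nu_b=\sum_{\a\in\Delta}c_\a\a^\vee\quad\text{with all }c_\a\ge0.$$
It is \emph{Hodge-Newton irreducible} if moreover all $c_\a>0$. Let $I_F$ be the inertia group.

\begin{conj}[\cite{CN}, \cite{Zh}]\label{conj}
For Hodge-Newton irreducible $(\l,b)$, the Kottwitz map $\eta_G$ identifies $\pi_0(X(\l,b)_P)$ with a coset of $\pi_1(G)_{I_F}^\s$.
\end{conj}

After the hyperspecial case \cite{Vi}, \cite{CKV}, \cite{N1} and the basic case \cite{HZ}, Chen and Nie \cite{CN} proved this for split groups. Nie \cite{N2} then treated unramified groups, and Gleason, Lim and Xu \cite{GLX} treated all groups over $p$-adic fields.

\subsection{} We define the tower, allowing several legs. Let $C\supseteq\kk$ be an algebraically closed complete non-archimedean field, and $\cx_C$ the Fargues-Fontaine curve of $F$ and $C$. Fix distinct closed points $\infty_1,\dots,\infty_r$ of $\cx_C$ and a tuple $\l=(\l_i)$, where $\l_i$ is a conjugacy class of cocharacters over the residue field of $\infty_i$. The definitions above apply with $\l^\diamond=\sum\l_i^\diamond$ and $\l^\natural=\sum\l_i^\natural$.

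Let $\ce_b$ be the $G$-bundle attached to $b$. The diamond $\Sht$ over $C$ classifies modifications of $\ce_b$ at the $\infty_i$, bounded by the $\l_i$, together with a trivialization of the modified bundle (see \cite{SW}, and \S\ref{cells} for signs). The group $G(F)$ acts on it, and we put $\Sht_K=\Sht/K$ for $K\subseteq G(F)$ compact open. For one leg and $K=P\cap G(F)$, there is a specialization map $\Sht_K\to X(\l,b)_P$, recalled in \S\ref{special}.

Rapoport and Viehmann \cite[Conjecture 4.30]{RV} predicted the components of this tower for local Shimura varieties. Building on \cite{Ch} and \cite{Gl}, the paper \cite{GLX} computes them when $F$ is $p$-adic, there is one leg, $(\l,b)$ is Hodge-Newton irreducible, and $G_\ad$ has no anisotropic factor. That proof rests on the open image of crystalline Galois representations. For function fields the tower was constructed by Hartl and Viehmann \cite{HV}. There we know of no earlier computation of its components for general groups, even split ones.

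\subsection{} For an acceptable pair put
$$J=\{\a\in\Delta;\ c_\a>0\},\qquad J'=J\cup\{\a\in\Delta;\ \<\a,\nu_b\>=0\}.$$
We will see that $J$ is a union of connected components of $J'$. We will also see that the simply connected cover $G_\scn$ of $G_\der$ has an $F$-parabolic subgroup geometrically conjugate to the one generated by the opposite Borel subgroup and the roots in $J'$. Let $\bH\subseteq G_\scn$ be generated by its unipotent radical and by the factor of type $J$ of a Levi subgroup. Let $H$ be the image of $\bH(F)$ in $G(F)$.

\begin{thm}\label{main}
Let $F$, $G$ and the number of legs be arbitrary, and let $(\l,b)$ be acceptable. Then $\pi_0(\Sht)\cong G(F)/H$ as $G(F)$-sets, and
$$\pi_0(\Sht_K)\cong K\backslash G(F)/H$$
for every compact open subgroup $K$. The same holds for the open subspaces where the modification has type exactly $\l$.
\end{thm}

Note that $\bH=G_\scn$ exactly when $(\l,b)$ is Hodge-Newton irreducible. The case of parahoric $K$ contains the theorem of Chen and Nie.

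\begin{cor}\label{adlv}
Conjecture \ref{conj} holds for all $F$, $G$ and $P$.
\end{cor}

Our second theorem shows that, at hyperspecial level, one point of $X(\l,b)_P$ already connects the whole tower above it. By the \emph{tube} of a closed point we mean the generic fiber of its formal neighborhood, an open subspace of $\Sht_K$.

\begin{thm}\label{local}
Let $P$ be hyperspecial, $K=P\cap G(F)$, and $(\l,b)$ Hodge-Newton irreducible. Let $x$ be any closed point of $X(\l,b)_P$, and let $\Sht_x\subseteq\Sht$ be the preimage of its tube. Then
$$\pi_0(\Sht_x)\cong K/(K\cap H).$$
Thus a connected component of $\Sht$ that meets $\Sht_x$ meets it in a connected set.
\end{thm}

For Lubin-Tate spaces this is a theorem of Strauch \cite{St}; a related result on Tate modules in characteristic $p$ is due to Lau \cite{La}. Theorem \ref{local} is false for general parahoric level, since the first covering of the Drinfeld half plane splits over the tube of a smooth point \cite{Te}.

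\subsection{} Theorem \ref{main} computes the monodromy of a $G(F)$-torsor over a period domain. We find this monodromy near the boundary, where the trivial bundle degenerates, and use no Galois representations. Semicontinuity reduces the problem to the least unstable bundles. For isotropic groups we then play a finiteness theorem against the simplicity of $G_\scn(F)$, an idea taken from \cite{GLX}. For anisotropic groups we use three commuting transitive actions. The passage from the tower to $X(\l,b)_P$ also follows \cite{GLX}.

We need the connectedness of period domains. For $p$-adic fields it is due to Gleason and Louren\c co \cite{GL1}, who credit the basic case to Hansen and Weinstein. We prove it for all $F$, borrowing from \cite{GL1} the dimension argument and the use of the open parabolic orbit in Lemma \ref{fiber}.

Section \ref{pre} collects the tools. Section \ref{proof} proves Theorem \ref{main} and Corollary \ref{adlv}, granting Proposition \ref{key}. That proposition is proved in Section \ref{iso} for isotropic groups and in Section \ref{aniso} for anisotropic groups. Section \ref{hyper} proves Theorem \ref{local}. Three elementary lemmas are postponed to the Appendix.

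\section{Preliminaries}\label{pre}

\subsection{} We use the language of \cite{Sch} and \cite{FS}. All v-stacks are over $*=\mathrm{Spa}(C,\co_C)$, and topological terms refer to their underlying spaces. \emph{Smooth} means $\ell$-cohomologically smooth of constant dimension for all $\ell\ne p$. Smooth diamonds are also required to be separated and locally spatial, and smooth maps to be separated and representable in locally spatial diamonds. Smooth maps are open. Geometric fibers are taken over points of rank one. The letter $\Lambda$ denotes a finite field of characteristic $\ell\neq p$ containing $\sqrt q$.

\begin{lem}\label{top}
(1) A smooth diamond is locally connected.

(2) Let $f:A\to B$ have connected geometric fibers. Assume $f$ is a surjection of v-stacks, or is open and topologically surjective. Then $f\i$ is a bijection on clopen subsets.

(3) Let $A$ be a smooth Artin v-stack and $B$ a smooth closed substack of codimension at least one. Then $A-B$ is dense, and restriction to $A-B$ is a bijection on clopen subsets.
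\end{lem}
\begin{proof}
(1) For a quasi-compact open $U$, the complex $R\G(U,\Lambda)$ is dual to $R\G_c(U,\omega_U)$, which is perfect by \cite[Proposition 23.12]{Sch}. So $U$ has finitely many clopen subsets.

(2) The base change of $A$ to a point $\mathrm{Spa}(C',C'^+)$ of $B$ is connected, since each of its points generalizes to the geometric fiber. So a clopen subset of $A$ is a union of fibers. It descends because $f$ is a quotient map \cite[\S12]{Sch}.

(3) Let $i$ be the inclusion of $B$ and $d$ the codimension. From $i^!\omega_A=\omega_B$ we see that $i^!\Lambda$ lies in degree $2d\ge2$. Hence $H^0(U,\Lambda)=H^0(U-B,\Lambda)$ for every open $U\subseteq A$.
\end{proof}

\begin{lem}\label{torsor}
Let $Z$ be a connected smooth diamond, $\tilde Z\to Z$ a torsor under a locally profinite group $\G$, and $\cc$ a component of $\tilde Z$. Then $K\cc$ is clopen for each compact open $K\subseteq\G$, we have $\cc=\bigcap_KK\cc$, and $\G$ is transitive on $\pi_0(\tilde Z)$.
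\end{lem}
\begin{proof}
The space $\tilde Z/K$ is \'etale over $Z$, hence locally connected. By Lemma \ref{profinite}, $K\cc$ is the preimage of one of its components. The sets $\G\cc$ therefore give an open partition of $Z$, which proves transitivity. The remaining claim holds because the stabilizer of $\cc$ is closed.
\end{proof}

We call this stabilizer the \emph{monodromy group} $\Mon(Z)$. It is defined up to conjugacy, and it can only shrink under pullback.

\subsection{}\label{bun} Unless stated otherwise, $G$ is now quasi-split, with a Borel pair $(T,B)$. For a Galois invariant $v$ in the span of the coroots, write $v=\sum c_\a(v)\a^\vee$, and write $v\ge0$ if all $c_\a(v)\ge0$. For $I\subseteq\Delta$ let $M_I$ be the standard Levi subgroup. Let $Q_I=M_IN_I$ be the parabolic subgroup in which $N_I$ consists of \emph{negative} roots. Let $\pr_M$ be the projection onto $M$-central vectors along the coroots of $M$.

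We use the following standard facts \cite{Ko1}, \cite[III.2]{FS}. Each $\s$-conjugacy class has a representative $b$ that is basic in the centralizer $M$ of its dominant (or antidominant) Newton point, and has that Newton point. Its $\s$-centralizer $G_b$ is an inner form of $M$, and we put $\JJ_b=G_b(F)$. If $G_{b,\ad}$ is isotropic, then $b$ can be taken in a smaller standard Levi subgroup. Otherwise $\JJ_b$ has a basis of compact open normal subgroups. For $c\in M(L)$ the invariant $\k_M(c)$ determines $\pr_M(\nu_c)$, and $\k_M$ is bijective on basic classes.

Let $Q=MN$ be as above and $\ce$ an $M$-bundle. The twisted group $N_\ce$ is an iterated extension of vector bundles. If $\ce=\ce_c$, their slopes are the numbers $\<\g,\nu_c\>$, where $\g$ runs over the positive roots outside $M$.

We need four results of Fargues and Scholze, all valid for arbitrary $F$. Base change to $C$ does not affect \'etale sheaves on $\Bun_G$, by \cite[V.2.3]{FS}.

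(B1) The stack $\Bun_G$ is smooth of dimension zero, and its points are the $\s$-conjugacy classes. The invariant $\k$ is locally constant, and $\nu$ decreases under generalization. The stratum of $b$ is smooth of dimension $-\<2\rho,\nu_b\>$. For basic $a$ the stratum is open and equal to $[*/\JJ_a]$, and there is an isomorphism $\Bun_G\cong\Bun_{G_a}$ sending $\ce_a$ to the trivial bundle \cite[III.2, III.4, IV.1]{FS}. Bundles of basic class are called semistable.

(B2) A vector bundle with nonnegative slopes has no $H^1$, both v-locally on the base and over geometric points. If the slopes are positive, its $H^0$ is a connected smooth diamond. If they are negative, its $H^0$ vanishes and its $H^1$ is a connected smooth diamond \cite[II.2.5, II.3.5, V.2.1]{FS}.

(B3) Let $c$ be basic in $M$, and suppose $N_{\ce_c}$ has negative slopes. Let $\cm_c$ classify $Q$-bundles whose Levi quotient is identified with $\ce_c$. This is a connected smooth diamond. The map $[\cm_c/\JJ_c]\to\Bun_G$ is smooth, and its image is the set of generalizations of $c$. The stalk at $c$ of an \'etale sheaf $\cs$ of $\Lambda$-modules on $\Bun_G$ is $\varinjlim H^0([\cm_c/K'],\cs)$, where $K'$ runs over the compact open subgroups of $\JJ_c$ \cite[V.3, V.4]{FS}.

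(B4) An object of $D(\Bun_G,\Lambda)$ is compact if and only if it has finite support and each of its stalks is compact in $D(\JJ_b,\Lambda)$. Hecke operators preserve compact objects \cite[V.4.1, IX.2.2]{FS}.

\subsection{}\label{cells} For a $G$-bundle $\ce$ on $\cx_C$, let $\Gr_\l(\ce)\subseteq\Gr_{\le\l}(\ce)$ be the spaces of modifications of $\ce$ of type $\l$ and of type at most $\l$. To fix signs, trivialize $\ce$ near the legs and choose uniformizers $\xi_i$ there. Let $\cl^+G$ be the product of the positive loop groups at the legs. Then $\Gr_\l$ is the $\cl^+G$-orbit of $\xi^{-\l}=(\xi_i^{-\l_i})$, with each $\l_i$ dominant. Such a modification lowers $\k$ by $\l^\natural$.

The cell $\Gr_\l$ is dense in $\Gr_{\le\l}$ \cite[Lecture 19]{SW}. It is an iterated affine space bundle over a product of flag varieties \cite[VI.2]{FS}. So it is connected and smooth, its dualizing complex is constant, and its $C$-points are dense.

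Suppose $\ce$ is an $M$-bundle. The $\cl^+Q$-orbit $\Gr^Q_\l$ of $\xi^{-\l}$ is the preimage in $\Gr_\l$ of the product of the open $Q$-orbits in the flag varieties. Its complement is thus a finite union of smooth strata of positive codimension. The projection $\Gr_\l^Q\to\Gr^M_\l$ is v-locally trivial with fiber $\cl^+N/\xi^{-\l}\cl^+N\xi^\l$. In particular it is open, with connected geometric fibers.

\begin{lem}\label{fiber}
If $N_\ce$ has positive slopes, then $\Gr^Q_\l\to\Gr^M_\l\times_{\Bun_M}\Bun_Q$ is a torsor under $\cn=H^0(N_\ce)$. This group is smooth and geometrically connected.
\end{lem}
\begin{proof}
Let $\cf$ be a point of $\Gr_\l^M$ with values in some perfectoid space. Since $\l$ is dominant, the isomorphism $N_\cf\cong N_\ce$ away from the legs extends to a homomorphism $N_\cf\to N_\ce$. A $Q$-bundle with Levi quotient $\cf$ is an $N_\cf$-torsor. By Beauville-Laszlo gluing, the fiber $\cl^+N_\ce/\cl^+N_\cf$ of $\Gr^Q_\l$ over $\cf$ classifies $N_\cf$-torsors together with a trivialization of the induced $N_\ce$-torsor. By (B2) such trivializations exist v-locally, and $\cn$ has the stated properties.
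\end{proof}

By Lemmas \ref{top}(2) and \ref{torsor}, pullback along an $\cn$-torsor does not change monodromy groups.

\section{Proof of the main result}\label{proof}

\subsection{} Fix a basic element $a$ and put $\G=\JJ_a$. A \emph{versal family} is a connected smooth diamond $Z$ with an action of a locally pro-$p$ group $\JJ$ and a smooth map $[Z/\JJ]\to\Bun_G$ which has finite image and Kottwitz invariant $\k(a)$. We write $Z^\sst$ for the semistable locus, and $\tilde Z\to Z^\sst$ for the $\G$-torsor of isomorphisms with $\ce_a$.

The charts $\cm_c$ are versal. So is $\Gr_\l(\ce_b)$ for basic $b$, because $[\Gr_\l(\ce_b)/\JJ_b]$ is open in the Hecke stack of type $\l$.

\begin{lem}\label{versal}
For a versal family, $Z^\sst$ is connected and dense. Let $\cc$ be a component of $\tilde Z$. For compact open $K'\subseteq\JJ$, the stabilizer $H_{K'}\subseteq\G$ of $K'\cc$ is open, $\pi_0(\tilde Z/K')=\G/H_{K'}$, and $\Mon(Z^\sst)=\bigcap_{K'}H_{K'}$.
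\end{lem}
\begin{proof}
Remove the non-basic strata from $[Z/K']$ one at a time. By (B1) and Lemma \ref{top}(3), $[Z^\sst/K']$ is connected and dense. Hence $Z^\sst$ is dense. A component of $Z^\sst$ is open, so it is stable under some $K'$, and is therefore all of $Z^\sst$.

The space $\tilde Z/K'$ is the fiber of $[Z/K']\to\Bun_G$ over $\ce_a$. It is a smooth diamond, so its components are open and have open stabilizers. They are the images of the sets $K'\cc$, by Lemma \ref{profinite}. Finally, for each compact open $K\subseteq\G$, the set $K\cc$ is stable under some $K'$, and then $H_{K'}\subseteq K\,\Mon(Z^\sst)$.
\end{proof}

Call $(G,a)$ \emph{simple} if $G_\ad$ is $F$-simple, $G_\der$ is simply connected, and $G=\mathrm{Res}_{F'/F}\GL_n$ in case $G_{a,\ad}$ is anisotropic. We then put $\G^+=G_{a,\der}(F)$. The following proposition is proved in Sections \ref{iso} and \ref{aniso}.

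\begin{prop}\label{key}
Let $(G,a)$ be simple and let $Z$ be a versal family with $Z^\sst\ne Z$. Then $\Mon(Z^\sst)\supseteq\G^+$.
\end{prop}

\begin{lem}\label{compact}
Let $(G,a)$ be simple with $G_{a,\ad}$ isotropic, and let $Z$ be versal. Assume that $\JJ$ has a basis of compact open normal subgroups, and has finitely many orbits on $\pi_0(\tilde Z/K)$ for some compact open $K\subseteq\G$. Then $\Mon(Z^\sst)\supseteq\G^+$.
\end{lem}
\begin{proof}
Every proper normal subgroup of $\G^+$ is finite and central \cite{Ti}, \cite{PR}. So $\G^+$ has no proper open normal subgroup.

Let $K'\subseteq\JJ$ be compact open and normal. Then $\JJ$ acts on $\G/H_{K'}$, commuting with $\G$. So the stabilizer $\G'\subseteq\G$ of the $\JJ$-orbit of the base point contains and normalizes $H_{K'}$. It is open and $K\backslash\G/\G'$ is finite, so it has finite index and contains $\G^+$. Thus $H_{K'}\cap\G^+$ is open and normal in $\G^+$, hence equal to it. Now apply Lemma \ref{versal}.
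\end{proof}

\subsection{} Call $(a,b,\l)$ \emph{acceptable} if $\k(b)-\k(a)=\l^\natural$ and
$$\d:=\nu_a+\l^\diamond-\nu_b\ge0.$$
Under $\Bun_G\cong\Bun_{G_a}$ these triples correspond to the acceptable pairs for $G_a$, with $c_\a=c_\a(\d)$. Let $Y\subseteq\Gr_\l(\ce_b)$ and $Y_\le\subseteq\Gr_{\le\l}(\ce_b)$ be the semistable loci. The space $\Sht$ for $G_a$ is the $\G$-torsor over $Y_\le$ of isomorphisms with $\ce_a$. Let $\tilde Y$ be its restriction to $Y$.

\begin{prop}\label{period}
For an acceptable triple, $Y$ is connected and dense in $\Gr_\l(\ce_b)$.
\end{prop}
\begin{proof}
For basic $b$ this is Lemma \ref{versal}. Otherwise we argue by induction on $|\Delta|$. Lemma \ref{maximum} gives $\b\in\Delta$ with $\<\b,\nu_b\>>0$ such that $\d-\pr_M\d\ge0$, where $Q=MN=Q_{\Delta-\{\b\}}$. Take $b\in M(L)$ with dominant Newton point, so that $N_{\ce_b}$ has positive slopes. Let $c$ be basic in $M$ with $\k_M(c)=\k_M(b)-\l^\natural$. Then $\nu_c=\nu_a-\pr_M\d$, so $(c,b,\l)$ is acceptable for $M$. By induction its semistable locus $Y^M\subseteq\Gr^M_\l$ is connected and dense.

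Let $\Phi$ be a geometric fiber of $\Gr^Q_\l$ over $Y^M$. We claim that $\Phi\cap Y$ is connected and dense in $\Phi$. If $c_\b(\d)=0$, then $c$ is basic in $G$ and $N_{\ce_c}$ has slope zero, so $\Phi\subseteq Y$ by (B2). If $c_\b(\d)>0$, then $N_{\ce_c}$ has negative slopes, and by Lemma \ref{fiber}
\begin{equation}\label{chart}
\Phi\to\cm_c\ \text{ is an $\cn$-torsor.}
\end{equation}
The claim then follows from Lemma \ref{versal}.

Let $Y'\subseteq Y$ be the part of $Y\cap\Gr^Q_\l$ lying over $Y^M$. By the claim it is dense in $\Gr_\l$. The map $Y'\to Y^M$ is open with connected nonempty geometric fibers. It is surjective, as bundles on the curve over $(R,R^+)$ do not depend on $R^+$. So $Y'$ is connected, and hence so is $Y$.
\end{proof}

\begin{lem}\label{finite}
If $K\subseteq\G$ is open and pro-$p$, then $\JJ_b$ has finitely many orbits on $\pi_0(\tilde Y/K)$.
\end{lem}
\begin{proof}
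At each leg, the extension by zero of the constant sheaf on the cell of type $\l_i$ lies in the triangulated category generated by the Satake sheaves, by induction on $\l_i$. So the Hecke functor with these kernels preserves compact objects, by (B4). Apply it to the extension by zero of $\text{c-Ind}_K^\G\Lambda$, and take the stalk at $b$. We find that $R\G_c(\tilde Y/K,\Lambda)$ is compact in $D(\JJ_b,\Lambda)$. This complex is a direct sum indexed by the $\JJ_b$-orbits of components. Each summand is nonzero by Poincar\'e duality, so the sum is finite.
\end{proof}

\begin{prop}\label{irred}
If $(G,a)$ is simple and all $c_\a(\d)>0$, then $\Mon(Y)\supseteq\G^+$.
\end{prop}
\begin{proof}
If $b$ is not basic, use \eqref{chart} over a $C$-point of $Y^M$. It gives $\Mon(Y)\supseteq\Mon(\cm_c^\sst)$, and Proposition \ref{key} applies to $\cm_c$.

Now let $b$ be basic. Then $\Gr_\l(\ce_b)$ is versal and $\l^\diamond$ is not central. By Proposition \ref{key} we are done whenever $Y\ne\Gr_\l$.

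Case (1): $G_{b,\ad}$ is isotropic. Then $b$ may be taken in a proper standard Levi subgroup $M$. A point of $\Gr_\l^M$ is an $M$-bundle whose Newton point has the noncentral projection $\nu_b-\pr_M\l^\diamond$. So $Y\neq\Gr_\l$.

Case (2): $G_{b,\ad}$ is anisotropic and $G_{a,\ad}$ is isotropic. Apply Lemmas \ref{compact} and \ref{finite}.

Case (3): $G_{a,\ad}$ is anisotropic. Passing to the curve of $F'$, and to all points above the legs, we may assume $G=\GL_n$. Then $a$ has slope $d/n$ with $d$ prime to $n$. Choose $0<k<n$ with $kd\equiv-1 \bmod n$. Let $c$ be the class whose Newton polygon has the same endpoints as that of $a$, and a single break at $(k,(kd+1)/n)$. The break lies $1/n$ above the chord.

Let $\l^*$ be the tuple of dominant conjugates of the $-\l_i$. The polygon of $\nu_b+\l^{*\diamond}$ is concave with the same endpoints, and its height over the chord at $k$ is a positive element of $\frac1n\ZZ$. So $(b,c,\l^*)$ is acceptable. By Proposition \ref{period}, $\ce_b$ is a modification of $\ce_c$ of type $\l^*$. Thus $\ce_c$ occurs in $\Gr_\l(\ce_b)$, and $Y\ne\Gr_\l$.
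\end{proof}

\subsection{}\label{change} In this subsection $G$ is arbitrary and $(\l,b)$ is acceptable. Define $Y\subseteq Y_\le$ as before. The map from the affine Grassmannian of $G_\scn$ to the neutral component of that of $G$ is bijective and ind-proper, hence an isomorphism. So $Y$ and $Y_\le$ depend only on the adjoint datum.

Each simple factor of $G_\ad$ has the form $G'_{a,\ad}$, where $(G',a)$ is simple and the center of $G'$ is a torus. For anisotropic factors this is the classification of \cite{BrT}. For the others it holds because basic classes lift along $G'\to G'_\ad$. In particular, Proposition \ref{period} for the quasi-split form of $G_\ad$ shows that $Y$ is connected and dense.

Fix $y\in Y(C)$ and a point of $\Sht$ above it. This trivializes $\ce_b$ away from the legs, and places $Y_\le$ in the neutral component of the space of modifications of the trivial bundle. So the family over $Y_\le$ lifts to a family of semistable, hence trivial, $G_\scn$-bundles. We obtain a $G_\scn(F)$-torsor $\Sht^\scn\to Y_\le$ with
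$$\Sht=G(F)\times^{G_\scn(F)}\Sht^\scn.$$
Up to conjugation by $G_\ad(F)$, this torsor depends only on $y$ and the adjoint datum. It is the product of the corresponding torsors for the simple factors. If $G_\der=G_\scn$, it is a fiber of a map $\Sht\to G(F)/G_\scn(F)$, and so it has the same monodromy as $\Sht$.

To study $\Sht^\scn$ we may therefore replace $G$ by the product of the groups $G'_a$. Indeed $\l$ lifts to this group, and so does $\ce_b$, which is a modification of the trivial bundle. Proposition \ref{irred} now gives the following.

\begin{cor}\label{factor}
The monodromy group of $\Sht^\scn$ over $Y$ contains the $F$-points of every $F$-simple factor of $G_\scn$ whose simple roots all lie in $J$.
\end{cor}

\subsection{} We prove Theorem \ref{main}. It suffices to find an $\bH(F)$-torsor $\ct\subseteq\Sht^\scn$ over $Y_\le$ such that $\ct$ and $\ct|_Y$ are connected. For then $\Sht$ maps continuously onto the totally disconnected space $G(F)/H$, and the fibers are images of $\ct$. The same argument applies to $\Sht_K$, and over $Y$. By \S\ref{change} we may work with an acceptable triple $(a,b,\l)$ for a quasi-split $G$ with $G_\der=G_\scn$. It is then enough to find $\ct$ inside $\Sht$, as a translate of it will lie in $\Sht^\scn$.

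If $\a\in J'-J$, then $0\le\<\a,\l^\diamond\>=\<\a,\d\>\le0$. So $\a$ is orthogonal to $J$ and to every $\l_i$. Put $Q=MN=Q_{J'}$, and take $b\in M(L)$ with dominant Newton point. The basic class of $M$ with invariant $\k_M(b)-\l^\natural$ has Newton point $\nu_a-\pr_M\d=\nu_a$, so we may take $a$ in this class. Twisting $Q$ by $a$ gives the $F$-parabolic subgroup $Q_a\subseteq G_a$ announced in the introduction. We have
$$\bH=\ker(Q_a\to\bar M_a),\qquad\text{where }\bar M=M/M_{J,\der}.$$
By (B2), the stack of $Q$-bundles whose Levi quotient has class $a$ is $[*/Q_a(F)]$.

First we construct $\ct$. Let $\cf$ be a geometric point of $Y_\le$. The $Q$-reduction of $\ce_b$ induces one of $\cf$. Its Levi quotient $\cf_M$ is a modification of $\ce_b$ of some $M$-dominant type $(\mu_i)$, and each $\l_i-\mu_i$ is a sum of positive coroots. The subbundle of $\ad\,\cf$ given by $\mathrm{Lie}\,N$ has degree
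$$\sum_i\<2\rho-2\rho_M,\l_i-\mu_i\>\ge0.$$
Since $\ad\,\cf$ is semistable of slope zero, this degree vanishes. So $\mu_i\le\l_i$ holds in $M$. Moreover $\ad\,\cf_M$ is a quotient of two subbundles of degree zero, so $\cf_M$ is semistable and has class $a$.

Thus $Y_\le$ lies in a single component of the affine Grassmannian of $Q$, and such a component is locally closed in that of $G$ \cite[VI.3.1]{FS}. The family over $Y_\le$ therefore lifts to $[*/Q_a(F)]$, giving a $Q_a(F)$-torsor $\Sht^Q\subseteq\Sht$. The induced family of $\bar M$-bundles is constant, because $\l$ is central in $\bar M$. So there is an equivariant map $\Sht^Q\to\bar M_a(F)$. Let $\ct$ be one of its fibers. It is an $\bH(F)$-torsor, since $H^1(F,\bH)=1$ by \cite{BrT}.

Next we show that $\ct$ is connected. The triple $(a,b,\l)$ is acceptable for $M$, with the same $\d$. Let $Y'\subseteq\Gr^Q_\l$ be the preimage of $Y^M$. It lies in $Y$, and it is dense in $Y_\le$ by Proposition \ref{period}. By Lemma \ref{fiber}, $\Sht^Q|_{Y'}$ is an $\cn$-torsor over $\tilde Y^M$. So its monodromy group is the preimage in $Q_a(F)$ of $\Mon(Y^M)$. By Corollary \ref{factor} for $M_a$, this preimage contains $\bH(F)$. Hence $\ct|_{Y'}$ is connected. It is dense in $\ct$, and Theorem \ref{main} follows. \qed

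\subsection{}\label{special} Now let $G$ be arbitrary. Let $C$ be the tilt of a completed algebraic closure of $L$, with the single leg given by this untilt. Write $P=\cg(\co_L)$ and $K=\cg(\co_F)$. Let $W(R)$ be the ring of $\co_F$-Witt vectors, which is $R[[t]]$ in equal characteristic. The leg is cut out by an element $\xi=t-[\varpi]\in W(\co_C)$. We use the following known facts.

(S1) There is a continuous specialization map $\Sht_K\to X(\l,b)_P$ whose image contains all closed points.

(S2) If $\cg$ is reductive, the tube of each closed point is connected.

(S3) Let $\cg$ be reductive and $(R,R^+)$ perfectoid over $C$. Let $\tilde b\in G(W(R^+)[1/\xi])$ be bounded by $\xi^\l$ and congruent to $g\i b\s(g)$ modulo the Teichm\"uller lift of a pseudo-uniformizer. Then $\tilde b$ defines an $(R,R^+)$-point of the tube of $gP$. The pullback of $\Sht\to\Sht_K$ to this point is the torsor of solutions $u\in\cg(W(R))$ of $\tilde b\s(u)=u$.

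For $p$-adic $F$ see \cite[Theorem 2 and \S2]{Gl}, \cite{GL2} and \cite[\S3]{GLX}. For function fields, the main theorem of \cite{HV} identifies our tower with the tower over the generic fiber of the Rapoport-Zink space of \cite{AH}. The reduced subscheme of that space is $X(\l,b)_P$ by \cite[Theorem 6.12]{HR}. Its completed local rings are those of the global Schubert variety \cite{Ar}, which is flat; this gives (S1). For reductive $\cg$ that variety is a constant reduced family, so (S2) follows from \cite[Satz 6.1]{Bo}. Statement (S3) is the rigidity of quasi-isogenies together with the definition of the Tate module.

\begin{proof}[Proof of Corollary \ref{adlv}]
By \cite[Corollary 4.4]{HZ} we may assume that $G$ is adjoint, so that $\pi_1(G)^\s_{I_F}$ is finite. The Kottwitz map $G(F)\to\pi_1(G)_{I_F}^\s$ is onto with kernel $KH$, by \cite[\S7]{Ko1} and \cite{HaR}. By Theorem \ref{main} and (S1), $X(\l,b)_P$ has at most $|\pi_1(G)^\s_{I_F}|$ components. On the other hand, $\eta_G$ maps the set of components onto a coset of $\pi_1(G)_{I_F}^\s$, by \cite[Lemma 6.1]{HZ}.
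\end{proof}

\section{Isotropic groups}\label{iso}

Let $(G,a)$ be simple. We reduce Proposition \ref{key} to certain charts, and then treat these charts when $G_{a,\ad}$ is isotropic.

\subsection{} Call a non-basic class $c$ \emph{minimal} if its only proper generalization in $\Bun_G$ is $a$. By (B1), every non-basic class with invariant $\k(a)$ has a minimal generalization. We represent $c$ as in (B3), so that $\nu_c$ is antidominant with centralizer $M$.

\begin{lem}\label{reduce}
It suffices to prove Proposition \ref{key} for $Z=\cm_c$ with $c$ minimal.
\end{lem}
\begin{proof}
Suppose the proposition fails for $Z$. Then $H_{K'}\not\supseteq\G^+$ for some $K'$. The $\G^+$-orbits in $\G/H_{K'}$ have a common cardinality $e>1$. If $e$ is finite, choose $\ell$ prime to $e$. Let $V$ be the quotient of $\Lambda[\G/H_{K'}]$ by its $\G^+$-invariants. It is a smooth representation with $V^{\G^+}=0$ and $V^{H_{K'}}\ne0$.

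Let $j:[*/\G]\to\Bun_G$ be the inclusion, and put $\cs=R^0j_*V$. Smooth base change \cite[Proposition 23.16]{Sch} gives
$$H^0([Z/K'],\cs)=H^0([Z^\sst/K'],V)=V^{H_{K'}}.$$
A nonzero section is nowhere zero on the connected dense semistable locus. Its support is closed, so it is nowhere zero. Hence $\cs$ has a nonzero stalk at every point in the image of $Z$. This image is open and contains a non-basic class, so it contains a minimal class $c$. But if $\Mon(\cm_c^\sst)\supseteq\G^+$, then the same formula for $\cm_c$, together with (B3), shows that the stalk at $c$ vanishes.
\end{proof}

\begin{lem}\label{minimal}
If $c$ is minimal, then $M$ is a maximal proper Levi subgroup and $G_{c,\ad}$ is anisotropic.
\end{lem}
\begin{proof}
Otherwise $c$ can be taken in a standard Levi subgroup $M_I\subseteq M$ with $|\Delta-I|\ge2$. Choose $\a$ with $\<\a,\nu_c\>\ne0$, and put $M'=M_{I\cup\{\a\}}\neq G$. By Lemma \ref{versal} and (B3), the class $c$ generalizes in $\Bun_{M'}$ to a basic class, whose Newton point is $\pr_{M'}\nu_c$. This vector is strictly shorter than $\nu_c$. It is not central in $G$, because every coefficient of the nonzero antidominant vector $\nu_c-\nu_a$ is negative. This contradicts minimality.
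\end{proof}

\subsection{} Let $G_{a,\ad}$ be isotropic and $c$ minimal. By Lemmas \ref{compact} and \ref{minimal}, it suffices to show that $\JJ_c$ has finitely many orbits on $\pi_0(\tilde\cm_c/K)$ for an open pro-$p$ subgroup $K$.

Take one leg. Choose a dominant $F$-rational cocharacter $\l$, central in $M$, such that $\nu_c+\l$ is dominant with centralizer $M$. Let $\ce_b$ be the $M$-bundle whose unique modification of type $\l$ is $\ce_c$. Then $(a,b,\l)$ is acceptable and $\JJ_b=\JJ_c$. By Lemma \ref{fiber}, the equivariant map $\Gr_\l^Q\to\cm_c$ is surjective. By Lemma \ref{top}(3), restricting $\tilde Y/K$ to $\Gr^Q_\l$ does not change its set of components. We obtain a $\JJ_c$-equivariant surjection
$$\pi_0(\tilde Y/K)\to\pi_0(\tilde\cm_c/K).$$
Lemma \ref{finite} now proves Proposition \ref{key} in the isotropic case.

\section{Anisotropic groups}\label{aniso}

Let $G_{a,\ad}$ be anisotropic and $c$ minimal. Replacing $F$ by $F'$, we may assume $G=\GL_n$. Then $\ce=\ce_a$ is a stable vector bundle, and $\G=D^\times$ for a division algebra $D$. By Lemma \ref{minimal}, $\ce_c=\ca\oplus\cb$ with $\ca$ and $\cb$ stable, where $\ca$ has the smaller slope. The chart $\cm_c$ is the space of extensions of $\cb$ by $\ca$, and $\tilde\cm_c$ is the space of exact sequences
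$$0\to\ca\to\ce\to\cb\to0.$$
Write $v=(\mathrm{rank},\deg)\in\ZZ^2$. The vectors $v_\ca$, $v_\cb$ and $v_\ce=v_\ca+v_\cb$ are primitive.

\begin{lem}
The vectors $v_\ca$ and $v_\cb$ form a basis of $\ZZ^2$.
\end{lem}
\begin{proof}
Suppose their determinant $m$ exceeds one. Then there is a lattice point $w=sv_\ca+uv_\cb$ with $0<s,u<1$ and $s\ne u$. Replacing $w$ by $v_\ce-w$ if necessary, we have $u>s$. Let $\cw$ be semistable with $v_\cw=w$. Its slope lies strictly between those of $\ce$ and $\cb$, so there is a nonzero map $f:\cw\to\cb$.

The induced map $\cb^\vee\otimes\ca\to\cw^\vee\otimes\ca$ goes between bundles with negative slopes, of degrees $-m$ and $-um$. It is not injective on $H^1$. Indeed, if its kernel is nonzero, then the $H^1$ of the kernel is nonzero and injects into $H^1(\cb^\vee\otimes\ca)$. If its kernel is zero, then the cokernel has positive degree and so has nonzero sections.

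Hence $f$ lifts to some nonsplit extension of $\cb$ by $\ca$. This extension is not semistable. It is not isomorphic to $\ca\oplus\cb$ either, since any nonzero map from $\cb$ to it would split it. By (B3) this contradicts the minimality of $c$.
\end{proof}

\begin{lem}\label{sub}
Over any geometric point, a nonzero map $\ca\to\ce$ is injective with cokernel isomorphic to $\cb$. Dually, a nonzero map $\ce\to\cb$ is surjective with kernel isomorphic to $\ca$.
\end{lem}
\begin{proof}
The image and its saturation have slopes between those of $\ca$ and $\ce$. So their classes lie in $\ZZ_{\ge0}v_\ca+\ZZ_{\ge0}v_\ce$. Their rank is at most that of $\ca$, so both classes equal $v_\ca$. Thus the cokernel is a bundle of class $v_\cb$. If it were not stable, it would have a quotient bundle of smaller rank with slope between those of $\ce$ and $\cb$. The class of that quotient would lie in $\ZZ_{\ge0}v_\ce+\ZZ_{\ge0}v_\cb$, which its rank forbids.
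\end{proof}

By Lemma \ref{sub}, $\tilde\cm_c$ is a torsor under each of the three commuting groups $\Aut(\ce)$, $\Aut(\cb)$ and $\Aut(\ca)$. The respective bases are
$$\cm_c^\sst,\qquad H^0(\ca^\vee\otimes\ce)-\{0\},\qquad H^0(\ce^\vee\otimes\cb)-\{0\}.$$
These are connected smooth diamonds, by Lemma \ref{versal}, (B2) and Lemma \ref{top}(3). So each of the three groups is transitive on $\pi_0(\tilde\cm_c)$.

Any $g\in\Aut(\ce)$ agrees with some $g'\in\Aut(\ca)$ on one component. Both commute with the transitive group $\Aut(\cb)$, so they agree on all components. As $g'$ commutes with $\Aut(\ce)$, the group $D^\times$ acts through an abelian quotient. Its commutator subgroup is $\SL_1(D)=\G^+$ by \cite{NM}. This finishes the proof of Proposition \ref{key}.

\section{Hyperspecial level}\label{hyper}

We prove Theorem \ref{local}, in the notation of \S\ref{special}. The group $\cg$ is reductive, and we choose $(T,B)$ over $\co_F$. Replacing $b$ by a $\s$-conjugate, we may assume $x=P$.

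By (S2) and Lemma \ref{profinite}, $K$ is transitive on $\pi_0(\Sht_x)$. By Theorem \ref{main}, the stabilizer of a component lies in $K\cap H$, which is the image of $\cg_\scn(\co_F)$. It remains to prove the opposite inclusion modulo $t^n$, for each $n$.

\subsection{} We first place $b$ in a smooth family. Choose a reduced expression $t^\l=s_1\cdots s_l\,\omega$ in the extended affine Weyl group, with $\omega$ of length zero. Let $z$ be a variable. Over $\co_L[z^{\pm1}]$, let $\iota_j:\SL_2\to\cg$ be the homomorphism attached to the simple affine root of $s_j$, with $z$ in place of $t$, and let $\dot\omega$ lift $\omega$. Put $\DD=\cg\times\SL_2^l\times\cg$ over $\co_L$, and
$$\theta_z(k,g_1,\dots,g_l,k')=k\,\iota_1(g_1)\cdots\iota_l(g_l)\,\dot\omega\,k'.$$
If $z$ is specialized to a uniformizer of a discrete valuation ring $A$ over $\co_L$, then $\theta_z(\DD(A))$ is the set of elements of type at most $\l$. In particular $b=\theta_t(h_0)$ for some $h_0\in\DD(\co_L)$.

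Let $\DD_n$ and $\cg_n$ be the Greenberg groups over $\kk$ of points modulo $t^n$. Let $\mathsf A_n$ be the $C$-affinoid of $\co_C$-points of $\DD_n$. As $\xi$ is a unit in $W(C)$, we can form
$$\mathsf B_n=\{(h,g)\in\mathsf A_n\times\cg_n;\ \theta_\xi(h)\s(g)=g\}.$$
By Lang's theorem this is a finite \'etale torsor over $\mathsf A_n$ under $K_n=\cg(\co_F/t^n)$. Its canonical reduction $\bar{\mathsf B}_n$ is finite over $\DD_n$ and equidimensional of the same dimension. The formal fibers of $\mathsf B_n\to\bar{\mathsf B}_n$ are connected, by \cite[Satz 6.1]{Bo}.

Let $S_n\subseteq K_n$ be the stabilizer of a point $y_n\in\bar{\mathsf B}_n$ over $h_0$. It follows that $S_n$ is the monodromy group of $\mathsf B_n$ over the residue polydisc of $h_0$. For compatible choices of the points, $S_n$ maps onto $S_1$. Truncated Teichm\"uller expansions, in formal coordinates at $h_0$, lift the perfected polydisc to $\DD(W(R^+))$. By (S3) the polydisc then maps to the tube of $x$, compatibly with the torsors. So it suffices to show that $S_n$ contains the image of $\cg_\scn(\co_F/t^n)$.

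\subsection{} For $\b\in\Delta$, let $\omega_\b$ be an antidominant $F$-rational character of $T$ that is orthogonal to $\a^\vee$ exactly for $\a\in\Delta-\{\b\}$. Let $V_\b$ be the Weyl module over $\co_F$ with lowest weight $\omega_\b$ and lowest weight vector $v_\b$. Put $m_\b=\<\omega_\b,\l\>$. Then $z^{-m_\b}\theta_z(h)$ acts on $V_\b$ by a polynomial in $z$. Let $A_\b(h)$ be its constant term.

Let $h\in\DD(\co_L)$ have reduction $\bar h$, and let $\nu$ be the Newton point of $\theta_t(h)$. The least slope of $t^{-m_\b}\theta_t(h)\s$ on $V_\b$ is $\<\omega_\b,\nu-\l^\diamond\>$. It is positive exactly when $A_\b(\bar h)\s$ is nilpotent. So Hodge-Newton irreducibility says that $A_\b(\bar h_0)\s$ is nilpotent for all $\b$.

Call $h$ \emph{ordinary} if no $A_\b(\bar h)\s$ is nilpotent and $\theta_z(\bar h)$ has type exactly $\l$ over $\kk[[z]]$. This is an open condition on $\bar h$. It holds when $\theta_z(h)=z^\l$, so the points of $\bar{\mathsf B}_n$ over ordinary $h$ are dense. Let $Q=MN$ be the parabolic subgroup in which $M$ is the centralizer of $\l^\diamond$ and $N$ consists of negative roots. Fix $\tau\in T(W(C))$ with $\xi^\l\s(\tau)=\tau$.

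\begin{lem}\label{ordinary}
Every $y\in\bar{\mathsf B}_n(\kk)$ over an ordinary $h$ is the reduction of a point $(h',e\tau\g)$ with $e\in P$ and $\g\in K_n$ such that $\g\i N(\co_F/t^n)\g$ fixes $y$.
\end{lem}
\begin{proof}
Schubert cells are smooth orbits, so $\theta_z(h)=k_1(z)z^\l k_2(z)$ with $k_i\in\cg(\co_L[[z]])$. The element $\theta_t(h)$ has Newton point $\l^\diamond$. The Hodge-Newton decomposition \cite[Theorem 4.1]{Ko2}, followed by Lang's theorem for $M$, gives $\theta_t(h)=et^\l\s(e)\i$ with $e\in P$.

Let $\hat K$ be the kernel of $\cg(W(\co_C))\to P$. The element $e\i k_1(t)$ lies in $P\cap t^\l Pt^{-\l}$. Writing it as a product of torus and root elements, we lift it to $\cg(W(\co_C))\cap\xi^\l\cg(W(\co_C))\xi^{-\l}$. It follows that
$$\theta_\xi(h)\in\hat Ke\xi^\l\s(e)\i\hat K.$$
So the residue polydisc of $h$ contains a point $h'$ with $\theta_\xi(h')=e\xi^\l\s(e)\i$. Moving the last coordinate of $h'$ gives the family $e\xi^\l k\s(e)\i$, with $k\in\hat K$.

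Let $\hat N_n$ be the residue polydisc of the identity in the Greenberg group of $N$. For $u\in\hat N_n$ put
$$k(u)=\xi^{-\l}u\xi^\l\s(u)\i\in\hat N_n.$$
Then $g=eu\tau$ solves the equation defining $\mathsf B_n$ at the parameter $k(u)$. This is a connected family, so it lies in one formal fiber. For $\g_0\in N(\co_F/t^n)$, the element $u=\tau\g_0\tau\i$ satisfies $k(u)=1$ and $eu\tau=e\tau\g_0$. Provided that $u\in\hat N_n$, it follows that $\g_0$ fixes the reduction of $(h',e\tau)$. The lemma then follows by translation.

It remains to see that $f=\a(\tau)$ lies in $W(\mathfrak m_C)$ for each root $\a$ of $N$. We have $\s^d(f)=\epsilon f$ for some $d\geq 1$, where $\epsilon$ is a nonempty product of Frobenius translates of $\xi$. Suppose the first $j$ Teichm\"uller coefficients of $f$ lie in $\mathfrak m_C$. Then the next one, $f_j$, satisfies $f_j^{q^d}-\bar\epsilon f_j\in\mathfrak m_C$, where $\bar\epsilon\in\mathfrak m_C$ is $\epsilon$ modulo $t$. Hence $f_j\in\mathfrak m_C$.
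\end{proof}

The fixed loci in $\bar{\mathsf B}_n$ of the finitely many conjugates of $N(\co_F/t^n)$ are closed. By Lemma \ref{ordinary} their union is dense, so it is everything. Therefore $S_n$ contains a conjugate of $N(\co_F/t^n)$.

\begin{lem}\label{noparabolic}
The group $S_1$ lies in no proper $\FF_q$-parabolic subgroup.
\end{lem}
\begin{proof}
Otherwise $S_1$ stabilizes the line of a vector $v\in\cg(\FF_q)v_\b$ for some $\b$. Let $\zeta\in C$ be $\xi$ modulo $t$. Consider the nowhere vanishing function on $\mathsf B_1$
$$\phi(h,g)=\zeta^{m_\b/(q-1)}gv\in V_\b\otimes C.$$
It satisfies $\phi=A\s(\phi)$, where $A=\zeta^{-m_\b}\theta_\zeta(h)$ is integral with reduction $A_\b(\bar h)$. Choose an affine neighborhood $\Omega\subseteq\bar{\mathsf B}_1$ of $y_1$ on which all stabilizers are contained in $S_1$.

Let $y\in\Omega$ and $(h',e\tau\g)$ be as in Lemma \ref{ordinary}. Then $N(\FF_q)$ stabilizes the line of $\g v$. By the Bruhat decomposition, this line lies in the $M(\FF_q)$-orbit of the line of $v_\b$. Modulo $t$ we have $|\omega_\b(\tau)|=|\zeta|^{-m_\b/(q-1)}$, and $|\a(\tau)|=1$ for the roots $\a$ of $M$. Hence $\|\phi(h',e\tau\g)\|=1$.

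The supremum of $\|\phi\|$ over $\Omega$ is attained on the whole preimage of a nonempty open subset of $\Omega$. The points $y$ above are dense, so this supremum is one. Thus $\|\phi\|\le1$ at a point over $y_1$. There $A_\b(\bar h_0)\s$ is nilpotent, so $\|\phi\|<1$. Now $\|\phi\|\le\|\phi\|^q$ forces $\phi=0$, a contradiction.
\end{proof}

By Hodge-Newton irreducibility, $\l^\diamond$ is noncentral in every $F$-simple factor. So Lemma \ref{overgroup} applies to a conjugate of $S_n$, and Theorem \ref{local} is proved.

\appendix
\section{}

\begin{lem}\label{profinite}
Let a profinite group $K$ act continuously on a topological space $Z$ with $Z/K$ connected. Then $K$ is transitive on $\pi_0(Z)$. The component of $z\in Z$ is the intersection of the preimages of its components in the spaces $Z/K'$, for $K'$ open and normal in $K$.
\end{lem}
\begin{proof}
Quotient maps by compact groups are open and closed. So each $Z/K'$ has finitely many components, which $K$ permutes transitively. Let $\cc$ be the intersection in the statement, and $S$ its stabilizer. By compactness $K\cc=Z$, so $\cc/S\to Z/K$ is a closed continuous bijection. Thus $\cc/S$ is connected. For the same reason each $\cc/(S\cap K')$ is connected.

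Let $A\ni z$ be clopen in $\cc$. The clopen set $\{s\in S;\ sz\in A\}$ is left invariant under some $S\cap K'$. For $s\in S\cap K'$, the symmetric difference of $A$ and $sA$ misses $Sz$. Its image in $\cc/S$ is a proper clopen subset, hence empty. So $A$ is stable under $S\cap K'$, and $A=\cc$.
\end{proof}

\begin{lem}\label{maximum}
Let $(a,b,\l)$ be acceptable with $b$ not basic. There is $\b\in\Delta$ with $\<\b,\nu_b\>>0$ and $\d-\pr_M\d\ge0$, where $M=M_{\Delta-\{\b\}}$.
\end{lem}
\begin{proof}
We use the following principle. If $c_\a(v)\ge0$ for $\a\notin I$ and $\<\a,v\>\ge0$ for $\a\in I$, then $v\ge0$. Indeed $\sum_{\a\in I}c_\a(v)\a^\vee$ is then $M_I$-dominant.

Put $E=\{\a\in\Delta;\ \<\a,\nu_b\>>0\}$. Choose $\b\in E$ minimizing $s=c_\b(\d)/c_\b(\rho^\vee)$. The principle with $I=\Delta-\{\b\}$ gives $s\rho^\vee-\pr_M\d\ge0$. So $c_\a(\d-\pr_M\d)\ge0$ for $\a\in E$. For $\a\notin E$ we have $\<\a,\d-\pr_M\d\>=\<\a,\l^\diamond\>\ge0$. Now apply the principle with $I=\Delta-E$.
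\end{proof}

Subgroups containing a unipotent radical were studied by Timmesfeld \cite{Tim}. We prove the case we need.

\begin{lem}\label{overgroup}
Let $\cg$ be reductive over $\co_F$, and let $Q=MN$ be a parabolic subgroup containing no simple factor of $\cg_\der$. Let $S\subseteq\cg(\co_F/t^n)$ be a subgroup containing $N(\co_F/t^n)$ whose image in $\cg(\FF_q)$ lies in no proper $\FF_q$-parabolic subgroup. Then $S$ contains the image of $\cg_\scn(\co_F/t^n)$.
\end{lem}
\begin{proof}
Let $S'$ be the preimage of $S$ in $\cg_\scn(\co_F/t^n)$, and $\Theta$ the image of $S'$ in $\cg_\scn(\FF_q)$. Since $S$ normalizes $\Theta$, the theorem of Borel and Tits \cite{BT} shows that $\Theta$ has no nontrivial normal $p$-subgroup.

We first show $\Theta=\cg_\scn(\FF_q)$. In this step we use $\FF_q$-points and relative roots, and we take the roots of $N_I$ to be positive. Put $G_\a=\<U_\a,U_{-\a}\>$. Let $I$ be minimal, among the subsets of the type of $Q$, such that $\Theta$ contains a conjugate of $N_I$. We may assume $N_I\subseteq\Theta$. Let $E$ be the set of simple roots $\a\perp I$ with $G_\a\subseteq\Theta$. This set is unchanged if $\Theta$ is conjugated by an element of $Q_I$.

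We claim that $\Theta\subseteq Q_{I\cup E}$. Otherwise choose a shortest $w\notin W_{I\cup E}$ such that $\Theta$ meets $Q_IwQ_I$. After conjugating by $Q_I$, the group $\Theta$ meets $wQ_I$, and so contains $wN_Iw\i$. Take a simple root $\a$ with $s_\a w<w$. As $w$ is minimal in $W_IwW_I$, both $\a$ and $-w\i\a$ are roots of $N_I$. So $G_\a\subseteq\Theta$. Then $\Theta$ contains $\<N_I,s_\a N_Is_\a\>\supseteq N_{I\cap\a^\perp}$, and the minimality of $I$ gives $\a\in E$. But $\Theta$ meets $s_\a wQ_I$, contrary to the choice of $w$. This proves the claim.

Now $N_{I\cup E}$ is normal in $\Theta$, so $I\cup E=\Delta$. Thus $I$ is a union of components of $\Delta$, and so it is empty. Hence $\Theta$ contains all the $G_\a$, which generate $\cg_\scn(\FF_q)$.

Each step of the congruence filtration of $S'$ therefore contains all $\cg_\scn(\FF_q)$-conjugates of $\mathrm{Lie}\,N(\FF_q)$. It remains to see that these span $\mathrm{Lie}\,\cg_\scn$, which can be checked over $\kk$. The span contains all root spaces, since the relative Weyl group moves any absolute root into $N$. For an absolute simple root $\g$, choose an $\FF_q$-point $u$ of the opposite unipotent radical of the Borel subgroup with nonzero $(-\g)$-coordinate. The toral component of $\mathrm{Ad}(u)X_\g$ is a nonzero multiple of $d\g^\vee(1)$. These vectors span the Lie algebra of the torus, because $\cg_\scn$ is simply connected.
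\end{proof}

\end{document}
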